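\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{claim}{Claim}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Generating sets of amalgamated 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be obtained by gluing two atoroidal 3--manifolds $M_1$ and $M_2$ along an incompressible surface $F$ of genus $g\ge2$. We prove that when the gluing distance is large, every generating $k$--tuple of $\pi_1(M)$ becomes standard, up to Nielsen equivalence, after at most $k/(g-1)$ stabilizations. This determines the rank $r(M)$ from the two pieces up to a factor of $1-1/g$. We then use the theorem to show that Li's formula for the Heegaard genus of an amalgamation fails for rank. There are acylindrical pieces for which every gluing has $r(M)\le r(M_1)+r(M_2)-\frac54g$.
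\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sintro}

A Heegaard splitting of genus $k$ of a closed 3--manifold $M$ provides $k$ generators for $\pi_1(M)$. Waldhausen asked whether the rank $r(M)$, the least number of generators, always equals the Heegaard genus $g(M)$. It does not \cite{BZ}, even for hyperbolic manifolds \cite{L2}. Of the two invariants, genus is much better understood under cutting and gluing. Extending work of Lackenby \cite{La} and Souto, Li \cite{L1} proved that if $M=M_1\cup_FM_2$ is glued by a sufficiently complicated map, then its splittings of small genus come from splittings of the pieces, and
\begin{equation}\label{Egenus}
g(M)=g(M_1)+g(M_2)-g(F).
\end{equation}
Among the questions that close \cite{L2} are whether there is such a theorem for rank, and whether \eqref{Egenus} holds for rank. For atoroidal pieces with incompressible boundary, we show that there is such a theorem and that \eqref{Egenus} is the wrong formula.

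\begin{definition}\label{Dadm}
Let $M_i$ be a compact connected orientable irreducible 3--manifold with incompressible boundary, and let $F_i$ be a component of $\partial M_i$ of genus $g\ge 2$. The pair $(M_i,F_i)$ is \emph{admissible} if
\begin{enumerate}
\item $M_i$ is not an $I$--bundle and is atoroidal, i.e., $\pi_1(M_i)$ contains no $\mathbb Z^2$, and
\item either $M_i$ is acylindrical or some essential annulus in $M_i$ meets $F_i$.
\end{enumerate}
Condition (2) is automatic if $\partial M_i=F_i$. We fix an essential simple closed curve $\alpha_i\subset F_i$. If $M_i$ is acylindrical, $\alpha_i$ is arbitrary. Otherwise it is a boundary curve of an annulus in the frontier of the characteristic submanifold. For $M=M_1\cup_FM_2$, obtained by identifying $F_1$ with $F_2$, we let $d(M)$ be the distance from $\alpha_1$ to $\alpha_2$ in the curve complex $\mathcal C(F)$.
\end{definition}

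This differs from the distance of amalgamation in \cite{L1} by at most a constant depending on $M_1$ and $M_2$, so either distance may be used below.

\begin{definition}
Two generating $k$--tuples of a group are \emph{Nielsen equivalent} if they differ by a sequence of \emph{Nielsen moves}: permuting entries, inverting an entry, or multiplying one entry by another. A \emph{stabilization} appends the identity element. A generating tuple of $\pi_1(M)$ is \emph{standard} if, for $(i,j)=(1,2)$ or $(2,1)$, it consists of a generating tuple of $\pi_1(M_i)$ followed by elements which, together with $\pi_1(F)$, generate $\pi_1(M_j)$.
\end{definition}

We write $b_1$ for the first Betti number. Recall that $b_1(M_i)\ge g$.

\begin{theorem}\label{Tmain}
Let $(M_1,F_1)$ and $(M_2,F_2)$ be admissible, with $F_i$ of genus $g$. For every $k$ there is a number $K=K(M_1,M_2,k)$ with the following property. If $M=M_1\cup_FM_2$ and $d(M)>K$, then every generating $k$--tuple of $\pi_1(M)$ is Nielsen equivalent to a standard tuple after $s$ stabilizations, where
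\[
(g-1)\,s\ \le\ k+2g-b_1(M_1)-b_1(M_2)\ \le\ k .
\]
\end{theorem}

Let $r(M_i,F)$ be the least number of elements that generate $\pi_1(M_i)$ together with $\pi_1(F)$. A shortest standard tuple has length
\[
\rho=\min\{\,r(M_1)+r(M_2,F),\ \ r(M_2)+r(M_1,F)\,\},
\]
a number which does not depend on the gluing.

\begin{corollary}\label{Crank}
If the two pairs are admissible and $d(M)$ is sufficiently large, then
\[
\Bigl(1-\frac1g\Bigr)\rho\ \le\ r(M)\ \le\ \rho .
\]
More precisely, $g\cdot r(M)\ge(g-1)\rho+b_1(M_1)+b_1(M_2)-2g$.
\end{corollary}

A Heegaard splitting can be turned upside down. So if $\partial M_2=F$, the number of 1--handles needed to build $M_2$ from $F$ is $g(M_2)-g(F)$, and the geometric counterpart of $\rho$ is the right side of \eqref{Egenus}. Our second theorem says that generating sets have no such symmetry.

\begin{theorem}\label{Texample}
For every $n\ge1$ there is a compact orientable hyperbolic 3--manifold $X$, with connected totally geodesic boundary $F$ of genus $4n$, such that
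\[
r(X)\ge 8n+1\qquad\text{and}\qquad r(X,F)\le 3n+1 .
\]
Hence for every compact $M_2$ with boundary $F$ and every gluing map,
\[
r(X\cup_FM_2)\ \le\ r(X)+r(M_2)-g(F)-n .
\]
\end{theorem}

If $M_2=X$, all the resulting closed manifolds are hyperbolic. For large distance, \eqref{Egenus} then gives $g(M)-r(M)\ge n$, which is another proof of the main theorem of \cite{L2}.

The closest earlier result to Theorem~\ref{Tmain} is due to Biringer and Souto \cite{BS1}, who computed the rank of a mapping torus whose monodromy has large translation distance. Related results under a lower bound on the injectivity radius are in \cite{So,NS,BS2}. For general amalgams over a malnormal subgroup, Weidmann \cite{W1} proved a lower bound for the rank with coefficient $1/3$. Our proof uses shortest carrier graphs, introduced by White \cite{Wh}, and it takes from \cite{So,BS1} the idea of controlling their subgraphs by convex hulls. The saving of generators in Theorem~\ref{Texample} comes from a piece generated by three elements, two of them conjugate, which is attached along an annulus. This device is Li's \cite{L2}; see also \cite{W2}.

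Theorem~\ref{Tmain} is weaker than its geometric model in three ways. We do not treat the case that $F$ is compressible or a torus, the number $K$ is not explicit, and we do not know whether the stabilizations are needed. All our manifolds are Haken, so the rank question for non-Haken manifolds remains open.

In section~\ref{Srank} we reduce Theorem~\ref{Tmain} to Proposition~\ref{Pstep}, which finds a closed surface group in the subgroup generated by part of a tuple. Moving this group into standard position costs a generator, but it lowers a Betti number by at least $g-1$. The proposition is proved in the next three sections. Section~\ref{Swalls} constructs many singular copies of $F$, few of which pass near any one point. Section~\ref{Shull} shows that a convex hull of bounded rank meets most of these copies either in closed covers or in narrow necks. Section~\ref{Scarrier} shows that a shortest carrier with only narrow necks would split $\pi_1(M)$ as a free product. The last two sections contain the examples.

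\section{A rank calculation}\label{Srank}

Corollary~\ref{Crank} follows at once from Theorem~\ref{Tmain}. We always have $r(M)\le\rho$, and the theorem applied with $k=r(M)$ gives $\rho\le r(M)+s$.

\begin{notation}
We write $G=\pi_1(M)=A*_CB$, where $A=\pi_1(M_1)$, $B=\pi_1(M_2)$ and $C=\pi_1(F)$. Let $T$ be the Bass--Serre tree, and let $e_0$ be the edge with stabilizer $C$. Its endpoints are $v_A$ and $v_B$. The stabilizer of an edge $e$ is $G_e$. We say $e$ is \emph{full} for a subgroup $L$ if $L\cap G_e$ has finite index in $G_e$. Homology has rational coefficients.
\end{notation}

We use three facts from group theory.

\begin{enumerate}
\item[(G1)] A finite-index subgroup of $G_e$ fixes no edge other than $e$. This follows from Lemma~\ref{Lannulus} below.
\item[(G2)] If two one-ended subgroups of $G$ intersect nontrivially, they generate a one-ended group. If $L$ is one-ended and $L\cap aLa^{-1}\neq1$, then $\gen{L,a}$ is one-ended. Both statements hold because, in a tree with trivial edge stabilizers, a nontrivial element fixes at most one vertex.
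\item[(G3)] Suppose $L_0*L_1=\gen{H,\by}$ with $H\le L_0$. By Nielsen moves on the tuple $\by$ and multiplications of its entries by elements of $H$, one can change $\by$ to $(\bz_0,\bz_1)$ with $L_0=\gen{H,\bz_0}$ and $L_1=\gen{\bz_1}$. This is the relative form of Grushko's theorem; see \cite{W1}.
\end{enumerate}
Tuples related by the moves in (G3) are called \emph{$H$--equivalent}.

A \emph{base} is either the trivial group or a subgroup $H=\gen{A',B'}=A'*_CB'$, where $C\le A'\le A$ and $C\le B'\le B$, and $A'$ and $B'$ are finitely generated and one-ended. A nontrivial base is one-ended, and $He_0$ is a subtree of $T$.

\begin{proposition}\label{Pstep}
Given $k$, the following holds when $d(M)$ is sufficiently large. Let $H$ be a base of rank at most $k$, and let $\by$ be a tuple of length at most $k$ with $G=\gen{H,\by}$. Then $\by$ is $H$--equivalent to a tuple for which either
\begin{enumerate}
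\item some subtuple generates a subgroup that fixes a vertex of $T$ and has a full edge, or
\item $H\ne1$ and there are disjoint subtuples $\by_A\subset A$ and $\by_B\subset B$ such that $L=\gen{H,\by_A,\by_B}$ equals $G$ or has a full edge outside $Le_0$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{Lhalf}
Let $\Sigma$ be a finite union of closed boundary components of an oriented 3--manifold $V$. If the intersection form is nondegenerate on a subspace $U\subset H_1(\Sigma)$, then the image of $U$ in $H_1(V)$ has dimension at least $\frac12\dim U$.
\end{lemma}
\begin{proof}
The kernel of $H_1(\Sigma)\to H_1(V)$ is isotropic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain} from Proposition~\ref{Pstep}]
Note that one stabilization, followed by Nielsen moves, appends any element we like to a generating tuple. We will bring the tuple into the form $(\ba,\bb,\by)$, where $A'=\gen{\ba}$ and $B'=\gen{C,\bb}$ define a nontrivial base. Put
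\[
\beta=b_1(A')+b_1(B')+|\by|,
\]
and let $s$ be the number of stabilizations made so far. We will maintain the inequality
\begin{equation}\label{Ebeta}
\beta+(g-1)s\le k+2g .
\end{equation}
In particular all tuples have length at most $2k+2g$, and we choose $K$ so that Proposition~\ref{Pstep} holds for this length.

\emph{The first step.} Apply the proposition with $H=1$. A subtuple generates a group $L$ which fixes a vertex and has a full edge. By (G1) the edge is incident to the vertex. After conjugating the whole tuple, which is a Nielsen equivalence, and perhaps exchanging the names of $M_1$ and $M_2$, we may assume that $L\le A$ and that $D=L\cap C$ has finite index $n$ in $C$. By Grushko's theorem we may pass to a smaller subtuple and replace $L$ by its one-ended free factor containing $D$.

Append representatives of the $n-1$ nontrivial cosets of $D$ in $C$. Let $\ba$ consist of these and the subtuple, and let $\bb$ be empty. Thus $A'=\gen{L,C}$ and $B'=C$. The map $H_1(L)\to H_1(A')$ is onto, and it kills the image of $U=\ker(H_1(D)\to H_1(C))$. The subspace $U$ is nondegenerate of dimension $2(n-1)(g-1)$. Lemma~\ref{Lhalf}, applied in the cover of $M_1$ corresponding to $L$, gives $b_1(A')\le b_1(L)-(n-1)(g-1)$. Since $b_1(B')=2g$, \eqref{Ebeta} holds.

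\emph{The inductive step.} Apply the proposition to $H=\gen{A',B'}$ and $\by$.

\emph{Case (1).} As before, we may assume that a subtuple $\bz$ of $\by$ generates a one-ended group $L$ which fixes an endpoint of a full edge $x^{-1}e_0$. Append $x$ to $\by$ and use it to conjugate $\bz$. Now $L\cap C$ has finite index in $C$, and $L$ lies in $A$ or $B$. The two cases are alike, so suppose $L\le A$. Move $\bz$ into $\ba$. The new group $A''=\gen{A',L}$ is one-ended by (G2). The kernel of the surjection $H_1(A')\oplus H_1(L)\to H_1(A'')$ contains the antidiagonal image of $H_1(L\cap C)$, which has dimension at least $g$ by Lemma~\ref{Lhalf}. Counting the new entry $x$, we see that $\beta$ drops by at least $g-1$.

\emph{Case (2).} Let $A^+=\gen{A',\by_A}$ and $B^+=\gen{B',\by_B}$, so that $L=A^+*_CB^+$, $L\cap A=A^+$ and $L\cap B=B^+$. Suppose first that $L$ has a full edge $e$ outside $Le_0$. By (G1), $e$ touches $Le_0$. After translating by $L$ we may suppose that $e=ae_0$ with $a\in A-A^+$, the case of $B$ being the same. Then $D=A^+\cap aCa^{-1}$ is a closed surface group.

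Write $A^+=L_0*L_1$, where $L_0$ is the one-ended free factor containing $A'$, and split $\by_A$ into $(\bz_0,\bz_1)$ by (G3). After translating $e$ by $A^+$, the group $D$ lies in $L_0$ or in $L_1$. If $D\le L_1$, we are in Case (1). If $D\le L_0$, append $a$, and move $\bz_0$ and $a$ into $\ba$. The new group $A''=\gen{L_0,a}$ is one-ended by (G2).

In the cover of $M_1$ corresponding to $L_0$, the groups $C$ and $D$ belong to different closed boundary components $F$ and $\Sigma$. Let $p\colon\Sigma\to F$ be the covering map. It preserves the boundary orientations. Put
\[
U=\{(u,-p_*u):u\in H_1(\Sigma)\}\subset H_1(\Sigma)\oplus H_1(F).
\]
The intersection form on $U$ is $u\cdot u'+p_*u\cdot p_*u'$. This equals the form of $\Sigma$ on $\ker p_*$, and $1+\deg p$ times that form on the orthogonal complement of $\ker p_*$. So it is nondegenerate, and the image of $U$ in $H_1(L_0)$ has dimension at least $g$. This image dies in $H_1(A'')$, because $a$ conjugates $D$ into $C$. Hence
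\[
b_1(A'')\le b_1(L_0)+1-g\le b_1(A')+|\bz_0|-(g-1),
\]
and again $\beta$ drops by at least $g-1$.

Each of these steps uses one stabilization and preserves \eqref{Ebeta}. So we eventually reach Case (2) with $L=G$. Move $\by_A$ into $\ba$ and $\by_B$ into $\bb$, and turn the other entries of $\by$ into the identity. The result is standard. Since $b_1(A)+b_1(B)\le\beta$, the bound on $s$ follows from \eqref{Ebeta}.
\end{proof}

\section{Singular copies of $F$}\label{Swalls}

\begin{lemma}\label{Lannulus}
Let $\gamma\in C$ represent an essential simple closed curve. If a nontrivial power of $\gamma$ fixes two edges of $T$, then $\gamma$ is within distance one of $\alpha_1$ or $\alpha_2$.
\end{lemma}
\begin{proof}
The power fixes $e_0$ and an adjacent edge, so it is one end of an essential singular annulus in some $M_i$. By the enclosing theorem \cite{JS,Jo}, it is homotopic in $F$ into the characteristic submanifold of $M_i$. Thus $\gamma$ can be isotoped off $\alpha_i$.
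\end{proof}

Since $\mathcal C(F)$ has infinite diameter, this proves (G1). It also shows that $M$ has no incompressible torus when $d(M)\ge3$. By Thurston's hyperbolization theorem we may then identify the interior of $M$ with $N=\HH/G$, where $G$ is cocompact or convex cocompact. For $L\le G$, we write $\Lambda_L$ for the limit set and $\CH(L)$ for its convex hull in $\HH$.

The length of $\alpha_i$ in $N$ is bounded in terms of $M_i$ alone. If $M_i$ is acylindrical, this is because the space of discrete faithful representations of $\pi_1(M_i)$ is compact up to conjugacy \cite{T1}. Otherwise it follows from \cite[Theorem 1.3]{T3}, which bounds the lengths of the cores of the frontier annuli over all such representations.

\begin{lemma}\label{Lcc}
A finitely generated subgroup $L\le G$ which fixes a vertex of $T$ or contains $C$ is convex cocompact.
\end{lemma}
\begin{proof}
If not, then by tameness \cite{Ag,CG} and the covering theorem \cite{Ca}, $L$ has a closed surface subgroup $L_0$ of finite index which is normal in a finite-index subgroup of $G$. If $C\le L$, then $C$ has finite index in $L$. So in both cases $L_0$ fixes a vertex. Being normal, it fixes all of $T$. Then $L_0$ is a closed surface subgroup of $C$, hence of finite index in $C$, and this contradicts (G1).
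\end{proof}

Let $\epsilon$ be smaller than the Margulis constant. A point is \emph{thick} if every essential loop through it has length at least $\epsilon$. A \emph{tube} is the closure of a component of the set of other points. A \emph{wall} is the union of the image of a pleated map $F\to N$, homotopic to the inclusion, with all the tubes that this image meets. All balls are closed.

\begin{lemma}\label{Lwalls}
There are $\epsilon$ and $\mu$, depending only on $M_1$ and $M_2$, with the following property. For every $J$, if $d(M)$ is sufficiently large, there are walls $W_1,\dots,W_J$ such that each tube, and each ball of radius $6$ in $N$, meets at most $\mu$ of them.
\end{lemma}
\begin{proof}
Let $\ell_0$ bound the lengths of $\alpha_1$ and $\alpha_2$. By \cite[Theorem 3.1]{Mi}, after increasing $\ell_0$, the curves of length at most $\ell_0$ in $N$ form a quasiconvex subset of $\mathcal C(F)$, with constant depending only on $\ell_0$ and $g$. In any hyperbolic metric on $F$, each point lies on an essential simple loop of length at most $\ell_1=\ell_1(g)$. Two curves of lengths at most $\ell_0$ and $\ell_1$ in the same metric are within a bounded distance $R$ in $\mathcal C(F)$.

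If $d(M)$ is large, quasiconvexity provides curves $\gamma_1,\dots,\gamma_J$ of length at most $\ell_0$, at distance more than $2R$ from each other and more than $R+1$ from $\alpha_1$ and $\alpha_2$. Let $f_j$ be a pleated map realizing $\gamma_j$. Choose $\epsilon<\ell_1$ so small that every loop of length at most $\ell_1$ based in a tube belongs to the cyclic group of that tube. Let $W_j$ be the wall determined by $f_j$.

Say that a nontrivial element of $G$ has \emph{type $j$} if it has a nontrivial power conjugate to a power of a simple curve within $R$ of $\gamma_j$. At every point of $W_j$ there is a loop of type $j$ and length at most $\ell_1$. No element has two types. Indeed, powers of distinct simple curves are not conjugate in $C$, so if they are conjugate in $G$ they fix two edges, contrary to Lemma~\ref{Lannulus}.

At a thick point, the number of homotopy classes of loops of length at most $\ell_1+24$ is bounded by some $\mu$. So a ball of radius $12$ about a thick point meets at most $\mu$ walls. A wall that meets a tube contains the boundary of that tube, which is thick, so a tube also meets at most $\mu$ walls. Finally, a ball of radius $6$ lies either in a tube or in a ball of radius $12$ about a thick point.
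\end{proof}

For each edge $e$, let $P_{j,e}\subset\CH(G_e)$ be the image of the $G_e$--invariant lift of $f_j$. Let $W_{j,e}$ be its union with the lifted tubes that it meets, and let $Z_{j,e}$ be the set of thick points of $W_{j,e}$. The boundary of a lifted tube is connected, so $Z_{j,e}$ is connected. It is $G_e$--invariant and contains points of $P_{j,e}$.

\begin{lemma}\label{Llocate}
For each $j$ there is a locally constant $G$--equivariant map $v_j$ from $\HH-\bigcup_eP_{j,e}$ to the vertices of $T$. If $H\neq1$ is a base and $\CH(H)$ misses $P_{j,e}$ for all $e\notin He_0$, then the values of $v_j$ on $\CH(H)$ lie in $He_0$.
\end{lemma}
\begin{proof}
Let $F_e$ be the $G_e$--invariant lift of the embedded surface $F$. Its two sides correspond to the two sides of $e$ in $T$. The lift of $f_j$ is homotopic to $F_e$ by a homotopy with uniformly bounded tracks. So counting crossings modulo $2$ assigns a side of $e$ to each point of $\HH-P_{j,e}$. This assignment is locally constant, and far from $F_e$ it agrees with the one given by $F_e$.

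For a point $x$ and a vertex $v$, let $n_x(v)$ be the number of edges $e$ for which $v$ is not on the side assigned to $x$. This number is finite, and $n_x(v)+n_x(v')\ge d_T(v,v')$. So the vertices minimizing $n_x$ form a bounded set. Let $v_j(x)$ be the center of this set. If the center is the midpoint of an edge, take the endpoint in $Gv_A$ instead.

Now let $e\notin He_0$. By (G1), $F_{e_0}$ is not in a bounded neighborhood of $F_e$. So $\CH(H)$ has points far from $F_e$ on the side of $e_0$. As $\CH(H)$ is connected and misses $P_{j,e}$, all its points are assigned this side. Hence for $x\in\CH(H)$, a step toward $He_0$ lowers $n_x$, and all the minimizers lie in $He_0$.
\end{proof}

\section{Intersection of walls with convex hulls}\label{Shull}

Fix $0<\delta<\min\{\epsilon/2,1/100\}$. Let $\kappa$ be the inradius of the isosceles hyperbolic triangle with base $2$ and height $\delta$. Let $Q\subset\HH$ be closed and convex. A point $x\in Q$ is \emph{deep} if $B(x,1)\subset Q$. It is \emph{narrow} if $Q\cap B(x,1)$ contains no totally geodesic disk of radius $\kappa$. Otherwise it is \emph{exposed}.

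\begin{lemma}\label{Lhull}
For every $p$ there is a number $\nu=\nu(M_1,M_2,p)$ with the following property. Let $L\le G$ be convex cocompact of rank at most $p$, and let $E\subset\HH$ be a union of at most $p$ orbits of $L$. Then $E\cup\CH(L)$ lies in a closed convex set $Q$ such that, for all but at most $\nu$ indices $j$ and for every edge $e$, either
\begin{enumerate}
\item $Z_{j,e}\subset Q$ and $e$ is full for $L$, or
\item every point of $Z_{j,e}\cap Q$ is narrow.
\end{enumerate}
If $E=\emptyset$, one may take $Q=\CH(L)$.
\end{lemma}
\begin{proof}
If $\Lambda_L=S^2$, then $L$ has finite index in $G$ and we take $Q=\HH$. Otherwise the domain of discontinuity $\Omega$ is open and dense, so each point of $E$ lies on a geodesic with both ends in $\Omega$. Adding at most $2p$ orbits of such ends to $\Lambda_L$ gives a closed invariant set $\Lambda$ whose convex hull $Q$ contains $E$. If $Q$ lies in a line, all its points are narrow. If not, $\partial Q/L$ is a complete hyperbolic surface homeomorphic to $(S^2-\Lambda)/L$, where a planar hull is counted twice \cite{EM}. The total genus of $\Omega/L$ is at most $b_1(L)\le p$. So $\partial Q/L$ has area at most $8\pi p$.

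Let $x$ be exposed, and let $\Delta\subset Q\cap B(x,1)$ be a disk of radius $\kappa$. Since $x$ is not deep, some half-space disjoint from $Q$ meets $B(x,1)$. In this half-space we can find a point $w\in B(x,3)$ at distance at least $1/2$ both from $Q$ and from the plane of $\Delta$. The disk $\Delta$ subtends a definite solid angle at $w$, and each segment from $w$ to $\Delta$ meets $\partial Q$. Hence the area of $\partial Q\cap B(x,3)$ has a positive lower bound depending only on $\kappa$.

If $x$ is also thick, then $B(x,3)$ maps to $\HH/L$ with multiplicity bounded in terms of $\epsilon$. So only boundedly many thick exposed points can be pairwise more than $6$ apart in $\HH/L$. It follows that all thick exposed points project into a bounded number of balls of radius $6$ in $N$. By Lemma~\ref{Lwalls}, these balls meet a bounded number $\nu$ of walls.

For any other $j$, no point of $Z_{j,e}$ is exposed. The deep points of $Z_{j,e}$ form a closed subset. It is also open, since a point near a deep point lies in $Q$ and is not narrow. As $Z_{j,e}$ is connected, either (2) holds or $Z_{j,e}\subset Q$. In the second case $\Lambda_{G_e}\subset\Lambda$. The added points are isolated in $\Lambda$, so $\CH(G_e)\subset\CH(L)$. Since $L$ acts cocompactly on $\CH(L)$, the group $G_e$ meets only finitely many cosets of $L$. Thus $e$ is full.
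\end{proof}

\begin{lemma}\label{Lbase}
Let $H\ne1$ be a base of rank at most $p$. For all but at most $\nu$ indices $j$, we have $Z_{j,e}\subset\CH(H)$ for every $e\in He_0$, and $W_{j,e}\cap\CH(H)=\emptyset$ for every $e$ that is not full for $H$.
\end{lemma}
\begin{proof}
The group $H$ is one-ended and convex cocompact, so $\Lambda_H$ is connected. Seen from a point $x\in\CH(H)$, it lies in no open hemisphere, so it contains two points at a right angle. Thus $\CH(H)$ contains a quarter of a unit disk centered at $x$, and $x$ is not narrow.

Apply Lemma~\ref{Lhull} with $Q=\CH(H)$. If $e\in He_0$, then $Z_{j,e}$ meets $P_{j,e}\subset Q$, so $Z_{j,e}\subset Q$. If $e$ is not full, then $Q$ misses $Z_{j,e}$. Since $Q$ is connected and lies in no lifted tube, it also misses the tubes of $W_{j,e}$.
\end{proof}

\section{Shortest carriers}\label{Scarrier}

We now prove Proposition~\ref{Pstep}. Take $\nu$ as in Lemma~\ref{Lhull} for $p=12k$. Put $q=2\nu+3\mu+1$, and assume that $d(M)$ is large enough to give $J>6kq+\nu$ walls. Let $m=|\by|$, and let $\mathbb F_m$ be the free group of rank $m$. We may assume that $H$ has no full edge outside $He_0$, since otherwise (2) holds with empty subtuples.

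Let $X_H=\CH(H)/H$, which is empty if $H=1$. A \emph{carrier} is a connected space $X$, obtained by attaching a finite graph to $X_H$ along vertices, with a map $X\to N$ extending the natural map on $X_H$. We require an identification $\pi_1(X)=H*\mathbb F_m$, natural on $H$, under which the basis of $\mathbb F_m$ maps to $\by$. If $H=1$, this is required only up to conjugacy. By (G3), a basis of any other free complement of $H$ in $\pi_1(X)$ maps to a tuple $H$--equivalent to $\by$.

Choose a carrier whose edges have the least total length, allowing edges of length zero. A minimum exists because we may retract into the compact convex core of $N$ and remove vertices of valence one or two outside $X_H$. This leaves at most $3m$ edges, and each of them is a geodesic segment.

Call an edge \emph{long} if it meets at least $2q$ walls, and \emph{short} otherwise. Cut each long edge at one point into two closed segments, each meeting at least $q$ walls. We call these segments \emph{arms}, and the components of the cut space \emph{clusters}. If $H\ne 1$, the cluster containing $X_H$ is the \emph{main cluster}. The \emph{group} of a cluster is the image of its fundamental group in $G$. Note that $\pi_1(X)$ is the free product of the fundamental groups of the clusters and a free group.

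By the choice of $J$, some wall $W_{j_0}$ misses all the short edges and, if $H\neq1$, satisfies Lemma~\ref{Lbase}. Write $v=v_{j_0}$. This map is constant on any lift of a connected union of short edges. So the group of any cluster other than the main one fixes a vertex of $T$. If such a group has a full edge, then (1) holds. We assume from now on that none does.

\begin{claim}\label{Cmain}
After an $H$--equivalence, the group of the main cluster is $\gen{H,\by_A,\by_B}$ for disjoint subtuples $\by_A\subset A$ and $\by_B\subset B$.
\end{claim}
\begin{proof}
Detach the short edges of the main cluster from $X_H$, so that each edge end on $X_H$ becomes a leaf. Let $\Gamma$ be a component of the resulting graph, and choose one of these leaves as its root. Lift the universal cover of $\Gamma$ so that the root lies in $\CH(H)$. By Lemmas~\ref{Llocate} and \ref{Lbase}, the value $w$ of $v$ on this lift is a vertex of $He_0$. After translating by $H$ we may assume $w\in\{v_A,v_B\}$. Then the loops of $\Gamma$ give elements fixing $w$.

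For each other leaf on $X_H$, take a path in $\Gamma$ from the root to that leaf and close it up in $X_H$. This gives an element $z$ such that the lifted leaf lies in $z\CH(H)$. Hence $z^{-1}w\in Hw$. Changing the closing path multiplies $z$ on the right by an arbitrary element of $H$, so we may assume that $z$ fixes $w$. These elements and bases of the groups $\pi_1(\Gamma)$, taken over all $\Gamma$, form a basis of a complement of $H$ in the fundamental group of the cluster.
\end{proof}

Suppose that (2) also fails. Then no cluster has group $G$, and if $L$ is the group of the main cluster, all its full edges lie in $Le_0$. We will reach a contradiction.

Fix a cluster with group $L$, and let $Y\subset\HH$ be the image of its universal cover. Let $\sigma=[o,c]$ be a lift of one of its arms, where $c$ is the cut point. Delete all lifts of this arm from the universal cover, keeping their initial points, and let $Y_0$ be the image of what remains. The set
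\[
Y_\sigma=Y_0\ \cup\bigcup_{l\in L-\{1\}}l\sigma
\]
is connected and contains $o$.

\begin{claim}\label{Cshort}
If $x\in\sigma$ is thick and $d(x,o)\ge1$, then $B(x,\delta)$ misses $Y_\sigma$.
\end{claim}
\begin{proof}
Suppose $y\in Y_0$ is within $\delta$ of $x$. Slide the initial point of the arm from $o$ to $y$ through the rest of the cluster. This replaces $[o,x]$ by $[y,x]$ and gives a shorter carrier.

Suppose next that $d(x,ly)\le\delta$ with $y\in\sigma$ and $l\ne1$. If $y\in[o,x]$, slide the initial point of $[y,c]$ from $y$ to $ly$, by way of $o$ and $lo$. This replaces $[y,x]$ by $[ly,x]$, so minimality gives $d(x,y)\le\delta$. If $x\in[o,y]$, the same argument applies with $l^{-1}$. In both cases $l$ moves $x$ by at most $2\delta<\epsilon$, although $x$ is thick.
\end{proof}

\begin{claim}\label{Cneck}
There is a point $x\in\sigma$ with $d(x,c)\ge1$ such that every geodesic segment from $c$ to $Y_\sigma$ meets $B(x,\delta)$.
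\end{claim}
\begin{proof}
By Lemma~\ref{Lcc}, $L$ is convex cocompact. Apply Lemma~\ref{Lhull} to the orbits of the endpoints of the short edges and arms of the cluster. We obtain a convex set $Q\supset Y$.

Remove a unit segment from each end of $\sigma$. The remaining segment meets more than $2\nu+\mu$ walls, so it lies in no tube. Among these walls choose $W_j$ satisfying Lemma~\ref{Lhull} for $Q$ and, if $H\ne1$, Lemma~\ref{Lbase} for $H$. The remaining segment contains a point $x$ of some $Z_{j,e}$. If $e$ were full for $L$, the cluster would be the main one and $e\in Le_0$. Then $x$ would lie in an $L$--translate of $\CH(H)$, and hence in $Y_0$, contrary to Claim~\ref{Cshort}. So $x$ is narrow.

Let $\Pi$ be the plane perpendicular to $\sigma$ at $x$. By the choice of $\kappa$, we have $\Pi\cap Q\subset B(x,\delta)$. By Claim~\ref{Cshort}, the connected set $Y_\sigma\subset Q$ misses $\Pi$, so it lies on the same side as $o$. A segment from $c$ to $Y_\sigma$ lies in $Q$ and crosses $\Pi$, and the claim follows.
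\end{proof}

Let $\widehat G$ be obtained from $\pi_1(X)$ by replacing the fundamental group of each cluster by its image in $G$. It is the fundamental group of a graph of groups whose edges are the long edges, with trivial edge groups. The natural map $\widehat G\to G$ is onto, and it is injective on the vertex groups.

An element of $\widehat G$ that is not conjugate into a vertex group has an axis in the tree of this graph of groups. The cut points along the axis give a sequence $(c_i)_{i\in\mathbb Z}$ in $\HH$, which the element shifts. The axis does not backtrack, so if $\sigma$ is the arm at $c_i$ on the side of $c_{i\pm1}$, then $c_{i\pm1}\in Y_\sigma$. By Claim~\ref{Cneck}, the segments $[c_i,c_{i\pm1}]$ have length at least $1-\delta$, and each makes an angle at most $\delta$ with its arm. The two arms at $c_i$ form a geodesic. Hence the broken geodesic through the $c_i$ has all angles at least $\pi-2\delta$. The planes bisecting its successive segments are then disjoint and nested, so the $c_i$ are distinct. Thus the element is nontrivial in $G$.

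Therefore $G\cong\widehat G$ is the free product of the cluster groups and a free group. As $G$ is one-ended, some cluster has group $G$. This contradiction proves Proposition~\ref{Pstep}, and with it Theorem~\ref{Tmain}.\qed

\section{A cobordism that is easier to generate from one end}\label{Scob}

In this section we construct, for each $h\ge2$, a 3--manifold $Y$ with two boundary components $S^-$ and $S^+$, of genus $h$ and $h+2$, such that
\[
r(Y,S^-)\le3\qquad\text{and}\qquad r(Y,S^+)\ge2 .
\]
If the three generators came from a handle decomposition, turning it upside down would give $r(Y,S^+)\le1$. The manifold $Y$ has three pieces.

\emph{The piece $V$.} Let $S$ be a closed orientable surface of genus $h$. Choose disjoint simple closed curves $u$ and $c$ whose union does not separate $S$. Let $\alpha$ be an embedded arc which misses $u$ and crosses $c$ three times, always in the same direction. Push the interior of $\alpha\times\{1\}$ into $S\times I$ and drill it out. The result is a compression body $V$ with $\pi_1(V)=\pi_1(S)*\gen x$, where $x$ is the meridian of the arc. Let $A_1$ and $A_2$ be annular neighborhoods of $u\times\{1\}$ and $c\times\{1\}$, and let $A_3$ be the annulus around the arc. The rest of the upper boundary of $V$ is a connected surface, which we call the \emph{face} of $V$.

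The cores of the three annuli, denoted $u$, $c$ and $x$, belong to a basis of $H_1(V;\mathbb Z)$. So none is a proper power, and no two have conjugate nontrivial powers. Homology also shows that $c$ is not conjugate into either free factor, and that no nontrivial power of $c$ or $x$ is conjugate into $\pi_1(S)$.

\emph{The piece $E$.} Take the orientable $I$--bundle over a once-punctured Klein bottle. Glue its vertical boundary to an annulus of slope $(3,1)$ on a solid torus. We obtain a 3--manifold $E$ with incompressible boundary of genus two and
\[
\pi_1(E)=\gen{a,b,v\mid a^2b^2=v^3}.
\]
This group is hyperbolic by \cite{BF}. The one-sided loop $a$ lifts to an embedded arc in the horizontal boundary joining the ends of an $I$--fiber. Close it up by an arc on the solid torus which, together with that fiber, forms a longitude. For one of the two choices of the fiber direction in the gluing, the resulting nonseparating simple curve represents $x_E=v^{-1}a$. Let $A_4$ be a neighborhood of this curve, and call the rest of $\partial E$ the \emph{face} of $E$.

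The element $x_E$ has cyclic length two in the amalgam, so it is not a proper power. Substituting $a=vx_E$ in the relation gives
\begin{equation}\label{Erel}
v=(v^{-1}x_Ev)\,x_E\,b^2 .
\end{equation}

\emph{The piece $D$.} This is a solid torus. Glue $A_1,A_2,A_3,A_4$, in this cyclic order, to four parallel longitudinal annuli in $\partial D$, so that the result $Y$ is orientable. The four remaining annuli of $\partial D$ are the \emph{gaps}. Let $S^-=S\times\{0\}$. The two faces and the four gaps form a connected surface $S^+$. Since $\chi(Y)=\chi(S)-2$, it has genus $h+2$. With suitable orientations,
\[
\Gamma=\pi_1(Y)=\gen{\pi_1(V),\pi_1(E),t,t'\mid x=x_E,\ \ tut^{-1}=x,\ \ t'ct'^{-1}=x}.
\]

\begin{lemma}\label{LY}
The pair $(Y,S^+)$ is admissible, no essential annulus has both ends on $S^-$, and $r(Y,S^-)\le3$.
\end{lemma}
\begin{proof}
The pieces are irreducible and the annuli are incompressible, so $Y$ is irreducible. Consider the tree dual to the annuli. Their groups form malnormal families in $\pi_1(V)$ and $\pi_1(E)$. So a nontrivial element that fixes an edge fixes exactly the star of one $D$--vertex, which has one edge of each of the four types. It follows that $\Gamma$ contains no $\mathbb Z^2$ and that $\gen x$ is malnormal. The subgroup $\pi_1(S^-)$ is also malnormal, because only edges of type $A_1$ carry elements conjugate into it within an adjacent copy of $\pi_1(V)$. So no essential annulus has both ends on $S^-$.

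Let $\Gamma$ act on a tree with trivial edge stabilizers. The groups $\pi_1(S)$ and $\pi_1(E)$ fix vertices, and hence so do $x$ and $c$. If $\pi_1(S)$ and $x$ fixed different vertices, then $c$ would be hyperbolic. So $\pi_1(V)$ fixes a vertex, and therefore so does $\Gamma$. Thus $\Gamma$ is one-ended and $\partial Y$ is incompressible. The annuli $A_i$ have their boundary on $S^+$. They are essential, since the first three do not separate and $A_4$ does not cut off a solid torus. As $S^-$ and $S^+$ have different genera, $Y$ is not an $I$--bundle.

Finally, consider the subgroup generated by $\pi_1(S)$ and the three elements $t$, $v^{-1}t'$ and $b$. It contains $x=tut^{-1}$, hence $\pi_1(V)$, hence $c$. So it contains
\[
(v^{-1}t')\,c\,(v^{-1}t')^{-1}=v^{-1}xv .
\]
By \eqref{Erel} it contains $v$, and then it contains $a$ and $t'$.
\end{proof}

Let $P=\pi_1(S^+)$, and let $\widetilde S$ be the $P$--invariant lift of $S^+$ to the universal cover of $Y$. Since the $A_i$ are essential, a lifted annulus has at most one boundary line on $\widetilde S$. So $\widetilde S$ meets a lifted piece in at most one lifted face or gap.

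\begin{lemma}\label{Lgaps}
If a nontrivial element $\gamma\in P$ preserves a lift $\widetilde D$ of $D$, then $\widetilde D$ meets $\widetilde S$.
\end{lemma}
\begin{proof}
The lifted pieces meeting $\widetilde S$ form a $\gamma$--invariant subtree, and $\gamma$ fixes the path from $\widetilde D$ to this subtree. If the lemma fails, the path is a single edge. Then, in a lift of $V$ or $E$, the element $\gamma$ preserves a lifted annulus $\widetilde A$ and a lifted face $\widetilde\Phi$ which are not adjacent. We rule this out in each piece.

The characteristic submanifold of $E$ consists of the $I$--bundle and the solid torus. No nontrivial power of $x_E$ is conjugate into either, so $\gamma$ preserves only one lift of $\partial E$. Within that lift, it preserves only the two faces adjacent to $\widetilde A$.

For $V$, let $\widehat V$ be the cover induced by the universal cover $\mathbb H^2$ of $S$. The face $\widetilde\Phi$ lies over a component $R$ of the complement of the lifts of $u\cup c$ in $\mathbb H^2$. Let $\Gamma_\Phi$ be the stabilizer of $\widetilde\Phi$, and let $\Gamma_R\le\pi_1(V)$ be the preimage of the stabilizer of $R$. Since $\alpha$ crosses $c$ coherently, a lift of $\alpha$ with an endpoint in $R$ meets $R$ in one terminal segment. Cutting $R$ along these segments leaves a simply connected surface. Hence, if we fill in all the drilled arcs of $\widehat V$ with no endpoint in $R$, the punctured region $R$ includes into the result by an isomorphism on $\pi_1$. This filling is invariant under the stabilizer of $R$, so it defines a retraction $\pi\colon\Gamma_R\to\Gamma_\Phi$.

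The image of $\widetilde A$ in $\widehat V$ is adjacent to the punctured region $R$. For $A_1$ and $A_2$, this is because the image of $\gamma$ in $\pi_1(S)$ preserves both $R$ and the corresponding lift of $u$ or $c$. For $A_3$, it is because $\pi(\gamma)=\gamma\ne1$, so the corresponding arc was not filled in. Thus $\widetilde A=\eta\widetilde A'$, where $\widetilde A'$ is adjacent to $\widetilde\Phi$ and $\eta\in\pi_1(\widehat V)\le\Gamma_R$.

The element $\gamma'=\eta^{-1}\gamma\eta$ preserves $\widetilde A'$ and so lies in $\Gamma_\Phi$. Applying $\pi$ shows that $\pi(\eta)^{-1}\eta$ commutes with $\gamma'$. By malnormality it preserves $\widetilde A'$. Hence $\widetilde A=\pi(\eta)\widetilde A'$ is adjacent to $\widetilde\Phi$.
\end{proof}

Next we define a height function. Choose a map $S\to\mathbb R/\mathbb Z$ which vanishes outside the annuli about $c$ and $u$, winds once across the first, and winds $p$ times across the second. Pull it back to $V$. It vanishes on the face and winds $\pm3$ times across $A_3$. Extend it by zero over $E$ and the gaps. For a suitable $p\in\{\pm2,\pm4\}$ its total winding around a meridian of $D$ is zero, and then it extends over $Y$. It induces a surjection $\theta\colon\Gamma\to\mathbb Z$ with $\theta(P)=0$.

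Lift the map to a real function which vanishes on $\widetilde S$. Each lift of $E$ now has an integer \emph{height}. Suppose $\widetilde D$ meets $\widetilde S$ in a gap. If the gap is next to $A_4$, the lift of $E$ attached to $\widetilde D$ has height $0$. If the gap is between $A_1$ and $A_2$, the height is $\pm p$. If it is between $A_2$ and $A_3$, the height is $\pm3$.

\begin{proposition}\label{Ptwo}
$r(Y,S^+)\ge2$.
\end{proposition}
\begin{proof}
Let $\Gamma_1=\pi_1(V\cup D)$, and let $\mathcal T$ be the tree of the splitting $\Gamma=\Gamma_1*_{\gen x}\pi_1(E)$. Its edges correspond to the lifts of $D$. Let $\mathcal T_0$ be the subtree spanned by the lifts of $V\cup D$ and $E$ that meet $\widetilde S$. It has one $P$--orbit of vertices of each type, and its $E$--vertices have height $0$.

Let $\mathcal T_1$ be the union of the edges with nontrivial stabilizer in $P$. By Lemma~\ref{Lgaps}, $\mathcal T_1$ is obtained from $\mathcal T_0$ by adding two $P$--orbits of leaves. These leaves are $E$--vertices whose heights have absolute values $|p|$ and $3$. The stabilizer in $\Gamma$ of each edge of $\mathcal T_1$ lies in $P$.

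Suppose $\Gamma=\gen{P,z}$, so that $\theta(z)=\pm1$. We may multiply $z$ on either side by elements of $P$. We first show that $z\mathcal T_1$ meets $\mathcal T_1$. If not, let $e^\pm$ be the first edge of the path from $\mathcal T_1$ to $z^{\pm1}\mathcal T_1$. These edges have trivial stabilizers in $P$. If $e^-\notin Pe^+$, then the translates of the connecting path concatenate without backtracking, and $\Gamma=P*\gen z$.

Otherwise we may assume $e^-=e^+$. Let $U$ be the half-tree beyond this edge. The axis or fixed set of $z$ lies in $U$. By the malnormality of $\gen x$, it is also the axis or fixed set of each $z^i$ with $i\ne0$. So $z^i(\mathcal T-U)\subset U$, while every nontrivial element of $P$ moves $U$ off itself. Again $\Gamma=P*\gen z$. This is impossible, as $\Gamma$ is one-ended.

Thus $z$ takes some vertex of $\mathcal T_1$ to a vertex of $\mathcal T_1$. There are two cases.

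\emph{Case (a).} This happens for a vertex of type $V\cup D$. Then we may assume $z\in\Gamma_1$, and $\gen{P,z}$ lies in the proper subgroup $\Gamma_1*_{\gen x}\pi_1(\partial E)$.

\emph{Case (b).} It happens only for $E$--vertices, say $zw=w'$. Their heights differ by one, so $w$ and $w'$ are leaves in different orbits. Let $e$ and $e'$ be their edges in $\mathcal T_1$. We have $ze\ne e'$, since we are not in Case (a). The stabilizers of $ze$ and $e'$ generate a noncyclic subgroup $L$ of a conjugate of $\pi_1(E)$.

A compact core for $L$ is atoroidal, has nonempty boundary, and is not a ball or solid torus. Hence $b_1(L)\ge2$. So the two cyclic groups generating $L$ are not conjugate in $L$, and no element of $L$ takes $ze$ to $e'$.

In the graph of groups $\mathcal T_1/P$, identify the two leaves by means of $z$ and give the new vertex the group $L$. The fundamental group of the result maps onto $\gen{P,z}$. By the previous paragraph, its Bass--Serre tree maps to $\mathcal T$ locally injectively, and hence injectively. So an $E$--vertex of $\mathcal T_0$ has the same stabilizer in $\gen{P,z}$ as in $P$. This stabilizer is the group of the face of $E$, which is a proper subgroup of $\pi_1(E)$.

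In both cases $\gen{P,z}\ne\Gamma$.
\end{proof}

\section{Failure of the genus formula for rank}\label{Sfail}

\begin{proof}[Proof of Theorem~\ref{Texample}]
By \cite{FMP}, there is a compact orientable hyperbolic 3--manifold $X_0$ with connected geodesic boundary of genus $6n$ and Heegaard genus $6n+1$. Thus $r(X_0,\partial X_0)\le1$. Its group has a presentation of deficiency $6n$ and is not free. A group with such a presentation and rank $6n$ is free \cite{Ma}, so $r(X_0)=6n+1$.

For $j=1,\dots,n$, let $Y_j$ be the manifold of section~\ref{Scob} whose boundary component $S^+$ has genus $g_j=6n-2j+2$. We construct $X_j$ by gluing $S^+\subset\partial Y_j$ to $\partial X_{j-1}$, with distance so large that Corollary~\ref{Crank} applies. Each $X_j$ is irreducible and has connected incompressible boundary. It is also atoroidal and acylindrical. Indeed, by induction an essential torus or annulus could be isotoped off $X_{j-1}$, and this contradicts Lemma~\ref{LY}. So $X_j$ is hyperbolic with geodesic boundary, and $(X_j,\partial X_j)$ is admissible.

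We claim that $r(X_j)\ge6n+2j+1$. Suppose $r(X_{j-1})\ge R$, where $R=6n+2j-1$. The Betti number of a 3--manifold is at least the total genus of its boundary, so $b_1(X_{j-1})\ge g_j$ and $r(Y_j)\ge b_1(Y_j)\ge2g_j-2$. Moreover,
\[
(2g_j-2)-(R+2)=6(n-j)+1>0 .
\]
Together with Proposition~\ref{Ptwo}, this shows that $\rho\ge R+2$ for the amalgamation $X_j$. Corollary~\ref{Crank} gives
\begin{align*}
g_j\,r(X_j)&\ge(g_j-1)(R+2)+g_j-2\\
&=g_j(R+1)+(2g_j-2)-(R+2)\ >\ g_j(R+1).
\end{align*}
So $r(X_j)\ge R+2$, as claimed.

Let $X=X_n$ and $F=\partial X$. Then $g(F)=4n$ and $r(X)\ge8n+1$. Starting from $F$, each $Y_j$ needs at most three generators by Lemma~\ref{LY}, and $X_0$ needs one. Hence $r(X,F)\le3n+1$. Finally, for any $M_2$ and any gluing map,
\[
r(X\cup_FM_2)\le r(M_2)+r(X,F)\le r(M_2)+r(X)-5n. \qedhere
\]
\end{proof}

\end{document}
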